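\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}

\title[Depth estimates and the sharp bottom spectrum]{Depth estimates and the sharp bottom spectrum under a scalar curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Cheng's inequality $\lambda_1\le (n-1)^2/4$ holds on every complete uniformly contractible $n$-manifold with scalar curvature at least $-n(n-1)$. We assume no bounded geometry, no form of the Novikov conjecture and no restriction on the dimension. In particular, the inequality holds on the universal covering of every closed aspherical manifold, and there equality forces the metric to be hyperbolic. This settles the scalar curvature version of Cheng's theorem, studied by Munteanu--Wang and conjectured by Wang--Zhu. The proof applies a depth estimate, derived from the recent spectral width theorem of OpenAI, to a bundle of $\mu$-bubble graphs over an interval.
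\end{abstract}

\maketitle

\section{Introduction}

The bottom spectrum of a complete Riemannian manifold $M^n$ is
\[
\lambda_1(M)=\inf\Big\{\int_M|\nabla\psi|^2:\ \psi\in C_c^\infty(M),\ \int_M\psi^2=1\Big\}.
\]
Cheng \cite{Cheng} proved that $\lambda_1(M)\le (n-1)^2/4$ if $M$ is non-compact and $Ric\ge-(n-1)$. The hyperbolic space attains this value. X.~Wang \cite{XW} showed that it is the only universal covering of a closed manifold to do so.

It is natural to weaken the hypothesis to $Sc\ge-n(n-1)$. Some topological condition is then necessary, because a small $2$-sphere factor can compensate for any amount of negative curvature. Moreover, the usual argument by volume growth is no longer available: Kazaras, Song and Xu \cite{KSX} found metrics on closed hyperbolic $3$-manifolds with $Sc\ge-6$ and volume entropy larger than $2$.

Recall that $M$ is \emph{uniformly contractible} (or geometrically contractible) if for each $r$ there is $R$ such that every ball $B(x,r)$ is contractible inside $B(x,R)$. Universal coverings of closed aspherical manifolds are the main examples. The following problem grew out of the work of Munteanu and Wang \cite{MW}, and an affirmative answer was conjectured by Wang and Zhu \cite{WZ}.

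\begin{prob}\label{prob}
Let $M^n$ be complete and uniformly contractible, with $Sc\ge-n(n-1)$. Is it true that $\lambda_1(M)\le (n-1)^2/4$?
\end{prob}

The known results in this direction are as follows.

\begin{example}\label{known}
Let $Sc\ge -n(n-1)$.

(a) (\cite{MW}) If $n=3$ and $M$ has finitely many ends and finite first Betti number, then $\lambda_1(M)\le1$.

(b) (\cite{WZ}, following \cite{Ono,Dav}) The sharp bound holds on the universal covering of a closed rationally essential manifold, provided this covering is spin and the fundamental group satisfies the strong Novikov conjecture. It also holds on uniformly contractible manifolds of bounded geometry under a coarse Novikov hypothesis. Wang and Zhu study the equality case as well. See \cite{Liu} for a related inequality on spin manifolds.

(c) (\cite{OAI1}) If $M$ is complete and uniformly contractible, then $\lambda_1(M)\le n(n-1)/4$. This is a consequence of Theorem \ref{width} below.
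\end{example}

Here (a) is proved with level sets of the Green's function and (b) with the Dirac operator. Weighted minimal hypersurfaces give related results for torical bands and enlargeable manifolds \cite{HKKZ,BZ}. Item (c) belongs to the recent work that proved the aspherical conjecture \cite{OAI2,OAI3}. It needs no extra hypothesis, but its constant is not sharp. The reason is that it concerns the operator $-4\Delta+Sc$, whereas Problem \ref{prob} concerns
\[
\mathcal L=-\gamma_n\Delta+Sc,\qquad \gamma_n=\frac{4n}{n-1}.
\]

We solve Problem \ref{prob} for the following larger class of manifolds.

\begin{definition}
A complete connected oriented Riemannian manifold is in the class $\mathcal U^+$ if it admits a smooth proper Lipschitz map of non-zero degree to a complete uniformly contractible Riemannian manifold of the same dimension.
\end{definition}

Every complete uniformly contractible manifold is in $\mathcal U^+$. If a closed oriented manifold has a map of non-zero degree to a closed aspherical manifold, then its covering associated with the kernel of the induced map on $\pi_1$ is also in $\mathcal U^+$. This covering need not be spin. For $n=2$, Problem \ref{prob} is Cheng's theorem, so we assume $n\ge3$ throughout.

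\begin{theorem}\label{main}
Let $M^n$ be in the class $\mathcal U^+$, with $Sc\ge-n(n-1)$. Then
\[
\lambda_1(M)\le\frac{(n-1)^2}{4}.
\]
Moreover, if equality holds and $M$ is a Riemannian covering of a closed manifold, then $M$ has constant sectional curvature $-1$.
\end{theorem}

Let $\mathfrak h$ denote the Cheeger constant. Cheeger's inequality $\mathfrak h^2\le4\lambda_1$ gives at once:

\begin{corollary}
Let $M^n$ be a closed aspherical manifold with $Sc\ge-n(n-1)$. Then its universal covering satisfies $\lambda_1(\tilde M)\le (n-1)^2/4$ and $\mathfrak h(\tilde M)\le n-1$. In each inequality, equality holds if and only if the metric is hyperbolic.
\end{corollary}

Theorem \ref{main} removes the Novikov hypotheses and the bounded geometry from Example \ref{known}(b) for aspherical and uniformly contractible manifolds. We do not treat general rationally essential manifolds.

Our depth estimate resembles one in the work of He \cite{He} on fiber bundles. He bounds the \emph{incompressible depth} of a compact manifold with $Sc\ge1$, that is, the distance from the boundary at which an essential hypersurface can lie. He then pulls deep regions of the base back to the total space of a bundle, so that the twisting of the fibers plays no role. We use a version of the depth in which the hypersurface is replaced by the inverse image of a point.

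\begin{definition}\label{depth}
Let $Y^n$ be a complete uniformly contractible Riemannian manifold, and let $A^n$ be a compact oriented Riemannian manifold with boundary. The $Y$-depth of $A$ is the supremum of $d(p,F(\partial A))$ over all smooth $1$-Lipschitz maps $F:A\to Y$ and all points $p\notin F(\partial A)$ at which $F$ has non-zero degree. It is $0$ if there is no such pair.
\end{definition}

\begin{theorem}\label{thmdepth}
Let $Y^n$ be as above and let $K,\sigma>0$. There is a constant $L=L(Y,K,\sigma)$ with the following property. If a compact oriented manifold $A^n$ has $Sc\ge-K$ and the first Dirichlet eigenvalue of $\mathcal L$ on $A$ is at least $\sigma$, then the $Y$-depth of $A$ is at most $L$.
\end{theorem}

The coefficient $\gamma_n$ cannot be increased, and the lower bound for $Sc$ cannot be dropped; see Sec.~\ref{examples}.

We now explain the difficulties and the ideas of the proof. A positive supersolution $u$ for $\mathcal L$ can be used as a weight only up to the coefficient $4$. To reach $\gamma_n$ we use it as a conformal factor. This produces positive scalar curvature, but it destroys the large scale geometry where $u$ is small, and it destroys uniform positivity where $u$ is large. Without a bound on the geometry there is no Harnack inequality to keep these two regions apart.

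We therefore use the whole family of conformal factors $1+e^{-y}u$, $y\in\R$, none of which decreases distances. For each $y$ we construct a $\mu$-bubble which is a graph, hence smooth in every dimension. Its mean curvature pays for the regions where $u$ is much smaller or much larger than $e^y$. The bubbles for different $y$ need not be nested. This does not matter: they form a bundle over the $y$-interval, and we only need to know that the total space contains a deep region of uniformly positive weighted scalar curvature.

The only recent result on which the proof relies is the width theorem of the preprint \cite{OAI1}. The $\mu$-bubble method is due to Gromov \cite{Gro}. The curvature identity for graphs, and graphs that escape to infinity along a hypersurface, go back to Schoen and Yau \cite{SY}. Weighted graph deformations are used in \cite{OAI2,OAI3}, and families of them in \cite{MWXYZ}. Lemma \ref{complete} is a relative of the shielding argument in \cite{LUY}. The constant $\frac{n-1}{n}$ in Lemma \ref{conformal} is the critical constant for quadratic decay of scalar curvature \cite{Chen}.

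Sec.~2 bounds the depth under a pointwise bound for the weighted scalar curvature. Theorem \ref{thmdepth} is proved in Sec.~3 and Theorem \ref{main} in Sec.~4, which ends with some examples. The appendix contains the facts about graphs that we use.

\section{$\mu$-bubble graphs and the depth of manifolds with boundary}

We write $\Delta=\Div\nabla$. For a metric $g$ and a smooth function $f$, the weighted scalar curvature is
\[
Sc(g,f)=Sc_g+2\Delta f-|\nabla f|^2=Sc_g-4e^{f/2}\Delta e^{-f/2}.
\]
The second expression shows that $Sc(g,f)\ge c$ implies
\begin{equation}\label{form}
\int\big(4|\nabla\psi|^2+Sc_g\,\psi^2\big)\ge c\int\psi^2\qquad\text{for all }\psi\in C_c^\infty .
\end{equation}
We use the following theorem, stated here after rescaling.

\begin{theorem}[\cite{OAI1}]\label{width}
For each $k\ge4$ there is a constant $C_k$ with the following property. Every complete connected Riemannian $k$-manifold without boundary that satisfies \eqref{form} with $c>0$ has a continuous map to a simplicial complex of dimension at most $k-2$, all of whose fibers have diameter at most $C_k/\sqrt c$.
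\end{theorem}

Given a manifold $N$ with data $(g,f)$ and a smooth function $z$ on $N$, set
\[
\phi=(1+|\nabla z|^2)^{-1/2},\quad Z=\phi\nabla z,\quad H(z)=\Div Z-Z(f),\quad \bar g=g+dz^2,\quad \bar f=f-\log\phi .
\]
Thus $\bar g$ is the metric of the graph of $z$ in $N\times\R$, $H(z)$ is its weighted mean curvature, and $|Z|<1$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{curv}
Suppose that $H=H(z)$ equals $h(x,z(x))$, where $h$ is smooth and $\partial_zh\ge0$. Then
\begin{equation}\label{curv1}
Sc(\bar g,\bar f)\ge Sc(g,f)+H^2-2|\nabla_xh|.
\end{equation}
If $f=0$ and $n=\dim N\ge3$, then
\begin{equation}\label{curv2}
Sc(\bar g,\bar f)\ge Sc_g+\Big(1+\frac{|Z|}{n-1}\Big)H^2-2|Z|\,|\nabla_xh|.
\end{equation}
\end{lemma}

\begin{lemma}\label{exist}
Let $N$ be closed and let $h$ be a smooth function on $N\times\R$ with $\partial_zh>0$. Suppose that $h(\cdot,z_-)<0<h(\cdot,z_+)$ for two constants $z_\pm$.
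\begin{enumerate}
\item The equation $H(z)=h(x,z)$ has a unique smooth solution. It satisfies $z_-<z<z_+$ and depends smoothly on parameters in $g$, $f$ and $h$.
\item Increasing $h$ does not increase the solution.
\item Let $I$ be a compact interval and $I'$ its closed $1$-neighborhood. Then $|\nabla z|\le C$ on $z^{-1}(I)$. Here $C$ depends only on $(N,g,f)$, on an upper bound for $|h|+|\nabla_xh|$ on $N\times I'$, and on a positive lower bound for $\partial_zh$ there.
\end{enumerate}
\end{lemma}

Theorem \ref{width} is about complete manifolds. To apply it to manifolds with boundary, we send the boundary to infinity along a graph.

\begin{lemma}\label{complete}
Let $A$ be a compact manifold with boundary, with $Sc(g,f)\ge c>0$, and put $\ell=3+8\pi\sqrt{2/c}$. There is an open subset $U$ of the interior of $A$ that contains all points at distance at least $\ell$ from $\partial A$, and that carries a complete metric $\bar g\ge g$ and a function $\bar f$ with $Sc(\bar g,\bar f)\ge c/2$.
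\end{lemma}

\begin{proof}
Let $N$ be the double of $A$, and extend $g$ and $f$ smoothly from $A$ to $N$. Put $d=\min\{\ell,\operatorname{dist}(\cdot,N\setminus A)\}$. Choose a smooth function $r$ with $|r-d|\le\frac12$ and $|\nabla r|\le2$.

Fix $\varrho\le\frac12$ smaller than the injectivity radius of $N$. For $x_0\in N$ consider the cap $b=(\varrho^2-\operatorname{dist}(x_0,\cdot)^2)^{1/2}$ on $B(x_0,\varrho)$. Its vector field $Z$ is $-\nabla\operatorname{dist}(x_0,\cdot)^2/(2\varrho)$. Hence $|H(\pm b)|\le k_0$ for a constant $k_0$ independent of $x_0$.

Since $\int_\R(t^2/8+c/16)^{-1}dt=\ell-3$, there is a smooth function $\eta=\eta(r)$ with
\[
\eta=k_0+2\ \text{ for }r\le1,\qquad \eta=-k_0-2\ \text{ for }r\ge\ell-1,\qquad |\eta'|\le\frac{\eta^2}{8}+\frac c{16}.
\]
Let $\varepsilon=\sqrt c/2$ and
\[
h(x,z)=\varepsilon\log\big(e^{\eta/\varepsilon}+e^{z/\varepsilon}\big).
\]
Then $\partial_zh>0$, $h>\max\{\eta,z\}$, and $h\to\eta$ as $z\to-\infty$. With $s=h-\eta>0$ we have $\nabla_xh=e^{-s/\varepsilon}\nabla\eta$, so
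\begin{equation}\label{riccati}
2|\nabla_xh|\le e^{-s/\varepsilon}\Big(\frac{(h-s)^2}{2}+\frac c4\Big)\le h^2+s^2e^{-s/\varepsilon}+\frac c4\le h^2+\frac c2 .
\end{equation}

For $j\ge1$ apply Lemma \ref{exist} to $h_j=h-e^{-z-j}$. The solutions satisfy $1>z_1\ge z_2\ge\cdots$. Let $z:N\to[-\infty,1)$ be their limit and $U=\{z>-\infty\}$. By Lemma \ref{exist}(3), for each $T$ the functions $\max\{z_j,-T\}$ are uniformly Lipschitz. Hence $z$ is continuous, $U$ is open, and the sets $\{z\ge-T\}$ are compact. By interior elliptic estimates, $z$ is smooth on $U$ and solves $H(z)=h(x,z)$ there. Since $z$ is proper on $U$, the metric $\bar g=g+dz^2$ is complete.

It remains to locate $U$. Suppose that $d(x_0)=\ell$, so that $\eta=-k_0-2$ on $B(x_0,\varrho)$. The cap has infinite slope at its boundary, so $z_j-b$ attains its minimum at an interior point $x$. At this point
\[
h(x,z_j(x))\ge H(z_j)\ge H(b)\ge-k_0 .
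\]
This bounds $z_j(x)$ from below, independently of $j$. Since $b$ is largest at $x_0$, we have $z_j(x_0)\ge z_j(x)$. Thus $x_0\in U$.

Suppose instead that $d(x_0)=0$, so that $h>k_0+2$ on $B(x_0,\varrho)$. At a maximum point $x$ of $z_j+b$ we have $h_j(x,z_j(x))\le H(-b)\le k_0$. This forces $z_j(x)\le-j$. Since $z_j(x_0)\le z_j(x)$, we get $x_0\notin U$.

So $U$ lies in the interior of $A$, and \eqref{curv1} and \eqref{riccati} give $Sc(\bar g,\bar f)\ge c/2$.
\end{proof}

\begin{proposition}\label{pointwise}
Let $Y^k$ be complete and uniformly contractible, with $k\ge4$, and let $c>0$. There is a constant $L_0(Y,c)$ that bounds the $Y$-depth of every compact oriented $k$-manifold $(A,g)$ for which $Sc(g,f)\ge c$ for some $f$.
\end{proposition}

\begin{proof}
Let $F$ and $p$ be as in Definition \ref{depth}, with $d(p,F(\partial A))>L_0$, where $L_0>\ell+1$ is to be chosen. Let $U$ be given by Lemma \ref{complete}. Choose a compact smooth domain $A_0\subset U$ whose interior contains all points at distance at least $\ell+1$ from $\partial A$. Then $F|_{A_0}$ has non-zero degree at $p$, and
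\[
d(p,F(\partial A_0))>L_0-\ell-1.
\]

Apply Theorem \ref{width} to the components of $(U,\bar g)$, on which $F$ is still $1$-Lipschitz. We obtain a map from $A_0$ to a complex of dimension at most $k-2$, such that $F$ sends each fiber to a set of diameter at most $C=C_k\sqrt{2/c}$. The image of this map is compact and has covering dimension at most $k-2$. Pulling back a fine cover of the image, we get a finite open cover of $A_0$, of multiplicity at most $k-1$, by sets whose $F$-images have diameter at most $C+1$.

Let $Q$ be the nerve of this cover, and let $\pi:A_0\to Q$ be given by a partition of unity. Send each vertex of $Q$ to a point in the $F$-image of the corresponding set. By uniform contractibility and induction over the skeleta, this extends to a map $\Psi:Q\to Y$ such that the distance between $\Psi\circ\pi$ and $F$ is bounded in terms of $Y$ and $C$. The same induction over a fine triangulation of $A_0$ gives a homotopy from $F$ to $\Psi\circ\pi$ whose tracks have diameter at most some $R=R(Y,C)$.

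Take $L_0=R+\ell+2$. Then the homotopy keeps $\partial A_0$ away from $p$, so $\Psi\circ\pi$ has non-zero degree at $p$. But the map $H_k(A_0,\partial A_0)\to H_k(Y,Y\setminus\{p\})$ that it induces factors through $H_k(Q,Q_0)$, where $Q_0$ is a subcomplex of a subdivision of $Q$ that contains $\pi(\partial A_0)$ and misses $\Psi^{-1}(p)$. This group vanishes because $\dim Q\le k-2$, a contradiction.
\end{proof}

\section{The spectral depth estimate: Proof of Theorem \ref{thmdepth}}

Fix $K,\sigma>0$ and choose $\vartheta\in(0,1)$ with $\vartheta\sigma-(1-\vartheta)K\ge\sigma/2$. Put
\[
\gamma=\vartheta\gamma_n,\qquad a=\frac{\gamma}{2(n-1)},\qquad \kappa=\frac{4(n-1)^2}{\gamma}-(n-1)(n-2).
\]
For $\gamma=\gamma_n$ the last formula would give $\frac{n-1}{n}$. Since $\gamma<\gamma_n$, we have
\begin{equation}\label{kappa}
\kappa>\frac{n-1}{n}.
\end{equation}
For $\rho\ge1$ define
\[
V(\rho)=\rho^{-2}\Big(\frac\sigma2-\Big(K+\frac\sigma2\Big)\rho^{-1/a}\Big).
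\]

\begin{lemma}\label{conformal}
Suppose that $Sc_g\ge-K$ and that $u>0$ satisfies $\mathcal Lu\ge\sigma u$. For $y\in\R$ let $\rho=\rho_y=(1+e^{-y}u)^a$ and $g_y=\rho^2g$. Then $g_y\ge g$ and
\[
Sc_{g_y}\ge V(\rho)+\kappa\,\rho^{-2}|d\rho|^2_{g_y}.
\]
\end{lemma}

\begin{proof}
By the choice of $\vartheta$,
\[
-\gamma\Delta u+Sc_g\,u=\vartheta\mathcal Lu+(1-\vartheta)Sc_g\,u\ge\frac\sigma2u .
\]
Hence $v=1+e^{-y}u=\rho^{1/a}$ satisfies $-\gamma\Delta v+Sc_g\,v\ge\frac\sigma2(v-1)-K$. Let $w=\log\rho$, so that $\Delta w=a\Delta v/v-|\nabla w|^2/a$. The conformal change formula gives
\begin{align*}
\rho^2Sc_{g_y}&=Sc_g-2(n-1)\Delta w-(n-1)(n-2)|\nabla w|^2\\
&=Sc_g-\gamma\frac{\Delta v}{v}+\kappa|\nabla w|^2\ \ge\ \rho^2V(\rho)+\kappa|\nabla w|^2 .
\end{align*}
Finally, $|\nabla w|_g=|d\rho|_{g_y}$.
\end{proof}

The function $V$ is negative near $\rho=1$ and tends to zero at infinity. We correct both defects with a mean curvature function that changes sign. This is the step that uses \eqref{kappa}.

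\begin{lemma}\label{potential}
There are constants $b>1$ and $B>2\delta>0$, depending only on $n,K,\sigma$, such that $h(\rho)=\delta-B\rho^{-b}$ and $c=\delta^2/2$ satisfy, for all $\rho\ge1$,
\[
V+h^2\ge c,\qquad V+\frac{n}{n-1}h^2-\frac{(\rho h')^2}{\kappa}\ge c .
\]
\end{lemma}

\begin{proof}
By \eqref{kappa} we can choose $b\in(1,2)$ such that $m=\min\{1,\frac n{n-1}-\frac{b^2}{\kappa}\}$ is positive. Write $q=B\rho^{-b}$, so that $h=\delta-q$ and $\rho h'=bq$. Since $\frac{2n}{n-1}\le3$, both expressions in the lemma are at least
\[
V+mq^2-3\delta q+\delta^2 .
\]
Outside a compact interval we have $V\ge\frac\sigma4\rho^{-2}$. So we can fix $B$ so large that $V+mq^2\ge\frac\sigma4\rho^{-2}$ for all $\rho\ge1$. By Young's inequality,
\[
3\delta B\rho^{-b}\le\frac\sigma4\rho^{-2}+C\delta^{2/(2-b)},
\]
where $C$ depends only on $B,b,\sigma$. The exponent $2/(2-b)$ is larger than $2$ because $b>1$. It suffices to take $\delta<B/2$ so small that $C\delta^{2/(2-b)}\le\delta^2/2$.
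\end{proof}

Let $h_y=h\circ\rho_y$. We have $2|dh_y|_{g_y}\le\kappa\rho^{-2}|d\rho|_{g_y}^2+(\rho h')^2/\kappa$. So the two lemmas give
\begin{equation}\label{two}
Sc_{g_y}+h_y^2\ge c,\qquad Sc_{g_y}+\frac n{n-1}h_y^2-2|dh_y|_{g_y}\ge c .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thmdepth}}]
The product $Y\times\R$ is uniformly contractible and has dimension $n+1\ge4$. With $L_0$ from Proposition \ref{pointwise}, put
\[
L=L_0(Y\times\R,\,c/16)+2.
\]
Suppose that a $1$-Lipschitz map $F:A\to Y$ has non-zero degree at $p$ and that $d(p,F(\partial A))>L$. We may assume that $A$ is connected. The first Dirichlet eigenfunction $u$ of $\mathcal L$ is positive in the interior. After removing a thin collar, we may assume that $u>0$ and $\mathcal Lu\ge\sigma u$ on all of $A$. Let $N$ be the double of $A$. Extend $g$ to a metric on $N$ and $u$ to a positive function on $N$. Then $g_y$ and $h_y$ are defined on $N$, and \eqref{two} holds on $A$.

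\textbf{Step 1: The fibers.} Choose $\tau>0$ with $\tau L\le\min\{\delta/4,\ c/(6B)\}$. For each $y$, Lemma \ref{exist} gives a solution $z_y$ of
\begin{equation}\label{fiber}
H(z_y)=h_y+\tau z_y
\end{equation}
on $(N,g_y)$ with $f=0$, and $z_y(x)$ is smooth in $(x,y)$. Let $(\bar g_y,\bar f_y)$ be the data of its graph.

Consider a point of $A$ where $|z_y|\le L$. Since $|h_y|\le B$, we have $H(z_y)^2\ge h_y^2-2B\tau L$ there. By \eqref{curv2} and \eqref{two},
\begin{equation}\label{fibercurv}
\begin{split}
Sc(\bar g_y,\bar f_y)&\ge(1-|Z|)\big(Sc_{g_y}+h_y^2\big)+|Z|\Big(Sc_{g_y}+\frac n{n-1}h_y^2-2|dh_y|_{g_y}\Big)-3B\tau L\\
&\ge c/2 .
\end{split}
\end{equation}

\textbf{Step 2: The two ends of the family.} Since $N$ is compact, $h_y$ converges uniformly to $\delta-B<-\delta$ as $y\to+\infty$, and to $\delta$ as $y\to-\infty$. Fix $y_0>0$ with $h_{y_0}\le-\delta/2$ and $h_{-y_0}\ge\delta/2$. At a minimum point of $z_{y_0}$ the left side of \eqref{fiber} is nonnegative. At a maximum point of $z_{-y_0}$ it is nonpositive. Hence
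\begin{equation}\label{ends}
z_{y_0}\ge\frac{\delta}{2\tau}\ge2L,\qquad z_{-y_0}\le-2L .
\end{equation}

\textbf{Step 3: The total space.} Let $X=A\times[-y_0,y_0]$ and define
\[
G:X\to Y\times\R,\qquad G(x,y)=(F(x),z_y(x)).
\]
By \eqref{ends}, $G(\partial X)$ is at distance more than $L$ from $(p,0)$. The homotopy $(F(x),(1-t)z_y(x)+ty)$ never sends a point of $\partial X$ to $(p,0)$. So the degree of $G$ at $(p,0)$ equals the degree of $F$ at $p$, and is non-zero.

For $\Lambda>0$ let
\[
\hat g=\bar g_y+\Lambda^2dy^2,\qquad \hat f(x,y)=\bar f_y(x),
\]
where $\bar g_y$ is the metric on the fiber $A\times\{y\}$. Each term of $Sc(\hat g,\hat f)$ that involves $y$-derivatives carries the factor $\Lambda^{-2}$. Since $X$ is compact,
\[
Sc(\hat g,\hat f)=Sc(\bar g_y,\bar f_y)+O(\Lambda^{-2})
\]
uniformly. On each fiber $G$ is $1$-Lipschitz, because $\bar g_y\ge g+dz_y^2$. Also $|dG(\Lambda^{-1}\partial_y)|=O(\Lambda^{-1})$. By \eqref{fibercurv} we can therefore fix $\Lambda$ so large that $|dG|_{\hat g}\le2$ on $X$, and $Sc(\hat g,\hat f)\ge c/4$ wherever $|z_y|\le L$.

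Choose a compact smooth domain $X_0\subset G^{-1}(B((p,0),L))$ whose interior contains the inverse image of the closed ball of radius $L-1$ about $(p,0)$. On $X_0$ we have $Sc(4\hat g,\hat f)\ge c/16$, and $G$ is $1$-Lipschitz for $4\hat g$. So the $(Y\times\R)$-depth of $(X_0,4\hat g)$ is at least $L-1$. This contradicts Proposition \ref{pointwise} and the choice of $L$.
\end{proof}

\section{The sharp bottom spectrum: Proof of Theorem \ref{main}}

\subsection{The inequality part}

We prove a more general statement, which we also need for the rigidity. Write
\[
\mathcal Q_g(\psi)=\int_M\big(\gamma_n|\nabla\psi|^2+Sc_g\,\psi^2\big)dv_g .
\]

\begin{proposition}\label{spectral}
Let $(M,g)$ be in $\mathcal U^+$, with scalar curvature bounded from below. Then there is no $\sigma>0$ such that $\mathcal Q_g(\psi)\ge\sigma\int_M\psi^2$ for all $\psi\in C_c^\infty(M)$.
\end{proposition}

\begin{proof}
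Let $F:M\to Y$ be as in the definition of $\mathcal U^+$. After rescaling $Y$ we may assume that $F$ is $1$-Lipschitz. Fix $p\in Y$. For any $R$, the inverse image of the closed ball of radius $R$ about $p$ is compact. A compact smooth domain that contains it in its interior has $Y$-depth at least $R$. If such a $\sigma$ existed, this would contradict Theorem \ref{thmdepth} for large $R$.
\end{proof}

If $Sc\ge-n(n-1)$, then
\[
\mathcal Q_g(\psi)\ge\gamma_n\Big(\lambda_1(M)-\frac{(n-1)^2}{4}\Big)\int_M\psi^2 .
\]
So Proposition \ref{spectral} proves the inequality in Theorem \ref{main}.

\subsection{The rigidity part}

Suppose now that $M$ covers a closed manifold and that $\lambda_1(M)=(n-1)^2/4$. We deform the metric in the direction of the first variation of $\mathcal Q_g$, as in Bourguignon's argument for scalar flat metrics. The deformation is not invariant under deck transformations, but Proposition \ref{spectral} does not require this.

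By \cite{FCS} there is $u>0$ with $\Delta u=-\lambda_1(M)u$. Write $u=e^{-(n-1)\beta/2}$, so that
\begin{equation}\label{beta}
\Delta\beta=\frac{n-1}{2}\big(1+|\nabla\beta|^2\big).
\end{equation}
By the Harnack inequality and Schauder estimates, $d\beta$ is bounded together with all its covariant derivatives. The same then holds for
\[
S=Sc_g+n(n-1)\ge0
\]
and for the symmetric tensor
\[
E=-Ric-(n-1)\big(\nabla^2\beta+d\beta\otimes d\beta\big)+\frac12\Big((n-1)(|\nabla\beta|^2-1)+S\Big)g .
\]
Put $e=S+|E|^2$.

\begin{lemma}\label{small}
For every $R>0$ we have $\inf_{x\in M}\int_{B(x,R)}e=0$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(M)$ write $\psi=u\chi$ and $\omega=u\nabla\chi$, so that $\nabla\psi=\psi\nabla\log u+\omega$. Let $\|\cdot\|$ be the $L^2$ norm for $g$. Integration by parts gives
\[
\mathcal Q_g(\psi)=\gamma_n\|\omega\|^2+\int S\psi^2 .
\]
Let $g_s=g+sE$ for small $s>0$. Then $\mathcal Q_{g_s}(\psi)=\mathcal Q_g(\psi)+s\dot{\mathcal Q}(\psi)+O(s^2)(\|\psi\|^2+\|\omega\|^2)$, where
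\[
\dot{\mathcal Q}(\psi)=\int\Big(\Div\Div E-\Delta\tr E-\langle Ric,E\rangle\Big)\psi^2-\gamma_nE(\nabla\psi,\nabla\psi)+\frac{\tr E}{2}\big(\gamma_n|\nabla\psi|^2+Sc_g\psi^2\big).
\]
We move the derivatives of $E$ onto $u^2$ by means of the identity
\[
u^2\Div\Div E-\langle E,\nabla^2u^2\rangle=\Div\big(u^2\Div E-E(\nabla u^2)\big)
\]
and its analogue for $\Delta\tr E$. All terms that contain $\nabla\chi$ contribute $O(\|\psi\|\,\|\omega\|+\|\omega\|^2)$. The remaining terms add up to $\int\langle E,E'\rangle\psi^2$, where
\[
E'=-Ric+\frac{\nabla^2u^2-(\Delta u^2)g}{u^2}-\gamma_n\frac{du\otimes du}{u^2}+\frac12\Big(\gamma_n\frac{|\nabla u|^2}{u^2}+Sc_g\Big)g .
\]
By \eqref{beta},
\[
\frac{\nabla^2u^2}{u^2}=-(n-1)\nabla^2\beta+(n-1)^2d\beta\otimes d\beta,\qquad \frac{\Delta u^2}{u^2}=\frac{(n-1)^2}{2}\big(|\nabla\beta|^2-1\big).
\]
Also $\gamma_nu^{-2}du\otimes du=n(n-1)d\beta\otimes d\beta$. It follows that $E'=E$. Therefore, for small $s$,
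\begin{equation}\label{variation}
\mathcal Q_{g_s}(\psi)\ge\frac{\gamma_n}{2}\|\omega\|^2+s\int e\psi^2-Cs^2\|\psi\|^2 .
\end{equation}

Suppose that the lemma fails for some $R$. Since $e$ is bounded and $M$ has bounded geometry, the Poincar\'e inequality gives
\[
\int_{B(x,R)}\chi^2\le C\int_{B(x,2R)}\big(|\nabla\chi|^2+e\chi^2\big)
\]
with $C$ independent of $x$. Multiply by $u(x)^2$ and integrate over $x\in M$. Since $\nabla\log u$ is bounded, we obtain $\|\psi\|^2\le C(\|\omega\|^2+\int e\psi^2)$. With \eqref{variation} this gives $\mathcal Q_{g_s}(\psi)\ge(s/C-Cs^2)\|\psi\|^2$.

For small $s>0$ the coefficient on the right is positive. The metric $g_s$ is bi-Lipschitz to $g$, so it is in $\mathcal U^+$, and its scalar curvature is bounded. This contradicts Proposition \ref{spectral}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main} (Rigidity part)}]
The function $e$ has bounded gradient. So Lemma \ref{small} gives points $x_i$ such that $\sup_{B(x_i,R)}e\to0$ for every $R$. Lift the functions $\beta-\beta(x_i)$ to the universal covering $\tilde M$, and use the cocompact group of isometries of $\tilde M$ to move the lifts of $x_i$ into a fixed compact set. A subsequence converges smoothly on compact sets. The limit, still denoted by $\beta$, satisfies \eqref{beta} on $\tilde M$, with $S\equiv0$ and $E\equiv0$.

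By \eqref{beta} and $S=0$, we have $\tr E=\frac{n-1}{2}(1-|\nabla\beta|^2)$. Hence $|\nabla\beta|=1$ and $\Delta\beta=n-1$. In particular $\nabla^2\beta(\nabla\beta,\cdot)=0$, and $E=0$ gives $Ric(\nabla\beta,\nabla\beta)=-(n-1)$.

We conclude as in \cite{XW}. The Bochner formula gives $|\nabla^2\beta|^2=n-1$, which is the equality case of the Cauchy--Schwarz inequality on $(\nabla\beta)^\perp$. Thus $\nabla^2\beta=g-d\beta\otimes d\beta$, and $\tilde M$ is a warped product $\R\times\Sigma$ with metric $d\beta^2+e^{2\beta}g_\Sigma$. A plane tangent to a level set has curvature $e^{-2\beta}K_\Sigma-1$. The curvature of $\tilde M$ is bounded, so letting $\beta\to-\infty$ shows that $\Sigma$ is flat. Hence $\tilde M$ has constant curvature $-1$.
\end{proof}

\subsection{Examples}\label{examples}

We close with examples showing that the hypotheses are needed.

\begin{example}
On the hyperbolic space, $-\gamma\Delta+Sc\ge(\gamma-\gamma_n)(n-1)^2/4$. So Theorem \ref{thmdepth} fails for every coefficient $\gamma>\gamma_n$.
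\end{example}

\begin{example}
Consider $\R\times\R^{n-1}$ with the metric $dt^2+e^{2w(t)}g_{\R^{n-1}}$, and let $u=e^{-(n-1)w/2}$. Then
\[
Sc=-2(n-1)w''-n(n-1)(w')^2,\qquad -\gamma_n\frac{\Delta u}{u}=2nw''+n(n-1)(w')^2 .
\]
For $w=t^2$ we get $\mathcal Lu=4u$. This metric is complete and has negative curvature, so it is uniformly contractible. Hence the lower bound for $Sc$ cannot be omitted in Theorem \ref{thmdepth} or in Proposition \ref{spectral}.
\end{example}

\begin{example}
For $n\ge4$, Graham and Lee \cite{GL} constructed non-hyperbolic Einstein metrics on the ball close to the hyperbolic one. They have negative curvature and $Sc=-n(n-1)$, and $\lambda_1=(n-1)^2/4$ by \cite{Lee}. So the rigidity in Theorem \ref{main} fails without a compact quotient.
\end{example}

\appendix
\section{Graphs of prescribed weighted mean curvature}\label{app}

Extend $f$ to $N\times\R$ independently of the second variable. The graph of $z$ has unit normal $\nu=Z-\phi\,\partial_z$. Its second fundamental form $\mathrm{II}=\nabla\nu$ has trace $\Div Z$. The tangential part of $\partial_z$ is $\partial_z^\top=\nabla^{\bar g}z$. It has length $|Z|$ and acts on functions on $N$ as $\phi Z$. Let
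\[
\mathcal D=\Delta_{\bar g}-\langle\nabla f,\nabla\,\cdot\,\rangle_{\bar g},\qquad Ric_f=Ric_g+\nabla^2f,\qquad H=H(z).
\]
Then $\mathcal Dz=\phi H$. Under a normal variation of speed $v$, the derivative of $H$ is $-\mathcal Dv-(|\mathrm{II}|^2+Ric_f(Z,Z))v$. The translation field $-\partial_z=\phi\nu-\partial_z^\top$ preserves the metric and the weight, so
\begin{equation}\label{jacobi}
\mathcal D\phi=-\big(|\mathrm{II}|^2+Ric_f(Z,Z)+Z(H)\big)\phi .
\end{equation}
If $H=h(x,z(x))$, then
\begin{equation}\label{ZH}
Z(H)=\frac{1-\phi^2}{\phi}\,\partial_zh+\langle Z,\nabla_xh\rangle .
\end{equation}

\begin{proof}[\textbf{Proof of Lemma \ref{curv}}]
The Gauss equation and the formula $\Delta_{\bar g}f=\Delta f-\nabla^2f(\nu,\nu)-\nu(f)\tr\mathrm{II}$ give
\[
Sc(\bar g,f)=Sc(g,f)-2Ric_f(Z,Z)+H^2-|\mathrm{II}|^2 .
\]
By the definition of $\bar f$, we have $Sc(\bar g,\bar f)=Sc(\bar g,f)-2\mathcal D\phi/\phi+|d\log\phi|^2_{\bar g}$. With \eqref{jacobi} this yields
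\[
Sc(\bar g,\bar f)=Sc(g,f)+H^2+2Z(H)+|\mathrm{II}|^2+|d\log\phi|^2_{\bar g}.
\]
By \eqref{ZH}, $Z(H)\ge-|Z|\,|\nabla_xh|$. This proves \eqref{curv1}, and also \eqref{curv2} at points where $Z=0$.

Now let $f=0$ and $Z\neq0$. Put $e_1=\partial_z^\top/|Z|$ and $k_1=\mathrm{II}(e_1,e_1)$. Differentiating $\phi=-\langle\nu,\partial_z\rangle$ gives $e_1(\phi)=-|Z|k_1$. Since $\tr\mathrm{II}=H$ and $\phi^2+|Z|^2=1$, the Cauchy--Schwarz inequality gives
\[
|\mathrm{II}|^2+|d\log\phi|^2_{\bar g}\ge\frac{k_1^2}{\phi^2}+\frac{(H-k_1)^2}{n-1}\ge\frac{H^2}{n-1+\phi^2}.
\]
For $n\ge3$ we have $|Z|\phi^2=|Z|(1+|Z|)(1-|Z|)\le(n-1)(1-|Z|)$. Hence the last fraction is at least $|Z|H^2/(n-1)$, which proves \eqref{curv2}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{exist}}]
Let $z_1,z_2$ be solutions for $h_1\le h_2$. At a maximum point of $z_2-z_1$ the gradients agree and $\nabla^2z_2\le\nabla^2z_1$, so $h_2(x,z_2)\le h_1(x,z_1)$. Since $\partial_zh_i>0$, this forces $z_2\le z_1$. This proves (2) and uniqueness. Evaluating the equation at the extrema of $z$ gives $z_-<z<z_+$.

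For (3), choose a cutoff function $0\le\zeta\le1$ supported in $I'$ and equal to $1$ on $I$. Since $\mathcal Dz=\phi H$ and $|dz|_{\bar g}\le1$, we have $|\mathcal D\zeta(z)|\le C$. Where $z\in I'$, \eqref{jacobi} and \eqref{ZH} give
\[
\mathcal D\phi\le C\phi-(1-\phi^2)\partial_zh .
\]
Suppose that $\phi-\varepsilon\zeta(z)$ has a negative minimum. At that point $z\in I'$ and $\phi<\varepsilon$, so
\[
0\le\mathcal D\big(\phi-\varepsilon\zeta(z)\big)\le2C\varepsilon-(1-\varepsilon^2)\inf_{N\times I'}\partial_zh .
\]
This is impossible for a suitable small $\varepsilon$. Hence $\phi\ge\varepsilon$ on $z^{-1}(I)$.

For existence, use the continuity method with the right-hand sides $th+(1-t)(z-\frac12(z_-+z_+))$, $t\in[0,1]$. There is a constant solution at $t=0$, and the bounds above give a uniform $C^1$ estimate. The equation is then uniformly elliptic, so the H\"older gradient estimate \cite[Chapter 13]{GT} and the Schauder estimates bound all derivatives. The linearized operator has negative zeroth order coefficient $-t\partial_zh-(1-t)$, so it is invertible. The implicit function theorem gives openness and the smooth dependence on parameters.
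\end{proof}

\end{document}
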